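\documentclass{amsart}
\usepackage{amssymb}

\title[Periodic orbits near critical levels in $\mathbb{R}^{2n}$]{Infinitely many periodic orbits near critical energy levels of Hamiltonian systems in $\mathbb{R}^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\mathrm{id}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}

\begin{document}

\begin{abstract}
We consider Hamiltonian systems with any number $n\geq 2$ of degrees of freedom. Suppose that the zero level of a smooth function $H:\R^{2n}\to\R$ contains a strictly convex singular hypersurface whose singularities are saddle-center equilibria. We prove that, for every small $E>0$, the corresponding part of $H^{-1}(E)$ carries infinitely many periodic orbits outside the center manifolds. No genericity, twist, symmetry or analyticity is assumed. For $n=2$ and real-analytic $H$ with one saddle-center this is a theorem of de Paulo and Salom\~ao, proved with transverse foliations. Our proof uses instead a recurrence theorem for Reeb flows with few closed orbits, which we deduce from Smith theory for products in generating function homology. The result applies to the system-bath Hamiltonians of reaction rate theory, for all values of the parameters.
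\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many systems in celestial mechanics and reaction dynamics have a potential well which, above a critical energy, communicates with the rest of phase space through narrow necks. Each neck is born at a saddle-center equilibrium, and the flow through it is well understood \cite{MacKay,Uzer}. The global question is what the opening of a neck forces on the dynamics inside the well.

With two degrees of freedom there is a good answer. De Paulo and Salom\~ao \cite{PS1,PS2} showed that, for a real-analytic system with a strictly convex critical level, the well contains infinitely many periodic orbits and infinitely many homoclinics at every energy slightly above the critical one. This has been extended to several necks \cite{PKSS} and to the restricted three-body problem, see \cite{LS} and the references there. It is now known that every Reeb flow on a closed $3$-manifold has a Birkhoff section \cite{CGE}. All these results reduce the flow to maps between surfaces, and their proofs are specific to three-dimensional energy levels.

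Much less is known with $n\geq 3$ degrees of freedom. The Birkhoff--Lewis theorem and the Poincar\'e--Birkhoff theorem of Moreno and van Koert \cite{MvK} give infinitely many periodic orbits under twist conditions. For dynamically convex Reeb flows on spheres, \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite{CGGM} obtain infinitely many closed orbits from a hyperbolic one. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} prove that such flows have at least $n$ closed orbits, and exactly $n$ or infinitely many if they are nondegenerate and centrally symmetric, see also \cite{CGG2}. None of these hypotheses is provided by a neck. In particular, for $n\geq3$ the hyperbolic Lyapunov orbit is replaced by an invariant $(2n-3)$-sphere, whose closed orbits need not be hyperbolic.

We prove that, in every dimension, a strictly convex well has infinitely many periodic orbits at each energy slightly above the critical one. The necks are responsible for this conclusion, since an irrational ellipsoid has only $n$ periodic orbits. We do not extend the statements of \cite{PS2} on homoclinics and entropy.

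The proof has two parts. If the well has finitely many periodic orbits, we close each neck with a long thin tube. This produces Reeb flows on spheres whose closed orbits, up to an arbitrarily large period, are those of the well, and in which an open set of fixed size stays away from itself for an arbitrarily long time. The main part of the paper is a recurrence theorem showing that these two properties are incompatible. We find classes in the generating function homology of the flow at times close to $T$ and $-T$, for a suitable large $T$, whose product is nonzero. A displaced open set would make the product vanish.

The homology is built from homogeneous generating functions, as in Givental \cite{Gi}, Th\'eret \cite{Th} and Sandon \cite{Sa}. Products and the Smith inequality were developed for generating functions on projective spaces by Allais \cite{Al}. Section \ref{sec_return} adapts the arguments of \cite{CGG} to a bounded range of periods. Lemma \ref{lem_dual} is an analogue of the duality in \cite{CHO}, and Lemma \ref{lem_smith}(a) is an analogue of results in \cite{GH,SZ}. The recurrence theorem is a counterpart of the one of Ginzburg and G\"urel \cite{GG} for pseudo-rotations of $\mathbb{C}P^n$. Their argument rests on quantum homology, whereas the symplectic homology of a star-shaped domain vanishes. The new step that replaces it is the use of Lemma \ref{lem_smith}(b) in Section \ref{sec_rec}.

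\section{Main result}

Let $n\geq2$ and equip $\R^{2n}$ with $\omega=\sum dy_j\wedge dx_j=\langle J\cdot,\cdot\rangle$. The Hamiltonian vector field of a smooth function $H$ is $X_H=J\nabla H$. A \emph{saddle-center} is a nondegenerate critical point of $H$ with Morse index one. In suitable affine symplectic coordinates $(x,y,z)\in\R\times\R\times\R^{2n-2}$, $z=(z_2,\dots,z_n)$, the quadratic part of $H$ at such a point is
\begin{equation}\label{eq_Q}
Q=\frac{\alpha}{2}(y^2-x^2)+\sum_{j=2}^n\frac{\omega_j}{2}|z_j|^2,\qquad \alpha,\omega_j>0.
\end{equation}

\begin{definition}
A set $S_0\subset H^{-1}(0)$ is a strictly convex singular subset if it bounds a compact convex body, the critical points of $H$ on it are saddle-centers $P_1,\dots,P_l$ with $l\geq1$, and the Hessian of $H$ is positive-definite on the tangent spaces of $S_0\setminus\{P_1,\dots,P_l\}$.
\end{definition}

For small $E>0$ a center manifold of $P_j$ meets $H^{-1}(E)$ in an invariant $(2n-3)$-sphere. It is the equator of a $(2n-2)$-sphere in $H^{-1}(E)$ whose open hemispheres are transverse to the flow. These $l$ spheres bound a compact subset $S_E\subset H^{-1}(E)$ near $S_0$, described in coordinates in Section \ref{sec_neck}.

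\begin{theo}\label{maintheo}
Let $H:\R^{2n}\to\R$, $n\geq2$, be smooth and let $S_0\subset H^{-1}(0)$ be a strictly convex singular subset. Then, for every sufficiently small $E>0$, the Hamiltonian flow has infinitely many geometrically distinct periodic orbits in $S_E\setminus\partial S_E$.
\end{theo}

To state the recurrence theorem we recall some index theory, see \cite{Long} and \cite[\S2]{CGGM}. For $\Phi$ in the universal cover $\widetilde{\rm Sp}(2k)$, let $\mu_-(\Phi)$ be the lower semicontinuous extension of the Conley--Zehnder index, $\nu(\Phi)=\dim\ker(\Phi-I)$ the nullity, and $\Delta(\Phi)=\lim\mu_-(\Phi^m)/m$ the mean index.
\begin{itemize}
\item[(I1)] $\Delta-k\leq\mu_-\leq\mu_-+\nu\leq\Delta+k$.
\item[(I2)] $|\Delta(\Phi\Phi')-\Delta(\Phi)-\Delta(\Phi')|$ is bounded by a constant $c_k$. Neither $\mu_-$ nor $\Delta$ decreases when the quadratic Hamiltonian generating $\Phi$ is increased. If this Hamiltonian is positive-definite, then $\mu_-\geq k$.
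\item[(I3)] (Bott's formula) $\mu_-(\Phi^m)=\sum_{\zeta^m=1}B(\zeta)$, where $B:S^1\to\Z$ is lower semicontinuous and is locally constant away from the eigenvalues of $\Phi$.
\end{itemize}
The index, nullity and mean index of a closed orbit $\gamma$ on a hypersurface in $\R^{2n}$ are those of its transverse linearized flow, an element of $\widetilde{\rm Sp}(2n-2)$ defined up to conjugation. They do not depend on the Hamiltonian defining the cooriented hypersurface. The mean index is also that of the full linearized flow in $\R^{2n}$.

A closed hypersurface $Y\subset\R^{2n}$ is \emph{star-shaped} if each ray from the origin meets it once, transversely. It carries the contact form $\lambda_0=\frac12\omega(w,\cdot)$, with Reeb flow $\varphi_t$. An \emph{$a$-box} in $Y$ is the image of an embedding of the closed ball of radius $a$ in $\R\times\R^{2n-2}$ which pulls the contact form back to $dt+\lambda_0$. Let $Z_R$ be the cylinder $\{x_n^2+y_n^2\leq R^2\}$.

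\begin{theo}\label{theo_rec}
Let $r\geq1$, let $T_1,\dots,T_r>0$, and let $\Phi_1,\dots,\Phi_r\in\widetilde{\rm Sp}(2n-2)$ satisfy $\mu_-(\Phi_i^k)\geq n+1$ for all $i$ and all $k\geq1$. Given $R,a,t_0>0$, there exist $t\geq t_0$ and $s>0$ with the following property.

Let $Y\subset Z_R$ be a star-shaped hypersurface with distinct simple closed Reeb orbits $\gamma_1,\dots,\gamma_r$ of periods $T_i$ and transverse linearized flows $\Phi_i$. Assume that every closed orbit of period at most $s$ is an iterate of some $\gamma_i$. Then $\varphi_t(U)\cap U\neq\emptyset$ for every $a$-box $U\subset Y$.
\end{theo}

Only finitely many derivatives are used in the proofs. Since center manifolds have finite smoothness, from Section \ref{sec_gf} on ``smooth'' means of class $C^k$ for a fixed large $k$.

\section{Applications}

The basic model of reaction rate theory couples a reaction coordinate to a bath of harmonic oscillators \cite{Zw}:
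\begin{equation}\label{eq_bath}
H=\sum_{j=1}^n\frac{y_j^2}{2}+W(x_1)+\sum_{j=2}^n\frac{\omega_j^2}{2}(x_j-c_jx_1)^2,\qquad \omega_j>0,\ c_j\in\R.
\end{equation}

\begin{prop}\label{prop_bath}
Suppose that $W<0$ and $(\sqrt{-W})''<0$ on a bounded open interval $I$, and that $W=0$ on $\partial I$. Suppose that each endpoint of $I$ is a regular point or a nondegenerate maximum of $W$, and that at least one is a maximum. Then $S_0=H^{-1}(0)\cap\{x_1\in\bar I\}$ is a strictly convex singular subset.
\end{prop}

\begin{proof}
The conclusion is invariant under all linear changes of variables. After such a change, $H=|\xi|^2+W(x_1)$ with $\xi\in\R^{2n-1}$. Then $S_0$ is the hypersurface of revolution $|\xi|=\sqrt{-W(x_1)}$. It bounds a convex body and has positive principal curvatures over $I$. Over a regular endpoint its tangent space is the $\xi$-space, where the Hessian is positive-definite. Over a maximum, $H$ has a nondegenerate critical point of index one.
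\end{proof}

The hypotheses hold for the metastable well $W=x^3-x^2$ and the double well $W=x^4-x^2$ with $I=(0,1)$, and for the periodic potential $W=-\sin^2x$ with $I=(0,\pi)$. Indeed $x\sqrt{1-x}$, $x\sqrt{1-x^2}$ and $\sin x$ have negative second derivative on these intervals. Theorem \ref{maintheo} gives the following.

\begin{theo}
For each of these three potentials, every $n\geq2$, and all frequencies $\omega_j$ and couplings $c_j$, the Hamiltonian \eqref{eq_bath} has infinitely many periodic orbits inside the well at every energy slightly above the barrier.
\end{theo}

\section{Generating functions on spaces of polygons}\label{sec_gf}

Homology has coefficients in $\F_p$, where $p$ is an odd prime chosen in Section \ref{sec_rec}. We write $H^{\rm BM}_*$ for Borel--Moore homology, the dual of cohomology with compact supports. For a closed cone in a Euclidean space it is the reduced homology of the link, shifted up by one.

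\subsection{Words}

A \emph{step} is a positively homogeneous Hamiltonian homeomorphism $\sigma$ of $\R^{2n}$, smooth away from $0$, such that $\sigma-\id$ has a small Lipschitz constant. It has a unique $2$-homogeneous generating function $f$, of class $C^1$ and smooth away from $0$, with
$$\sigma(w)-w=J\nabla f\Big(\frac{w+\sigma(w)}2\Big).$$
The step $\sigma^{-1}$ has generating function $-f$. If steps $\sigma_\theta$ satisfy $\partial_\theta\sigma_\theta=X_{h_\theta}\circ\sigma_\theta$, then the Hamilton--Jacobi equation reads $(\partial_\theta f_\theta)(\frac12(w+\sigma_\theta w))=h_\theta(\sigma_\theta w)$. So the generating function of the time-$t$ map of a positive Hamiltonian increases strictly with $t$ away from $0$. For $t>0$ it also increases with the Hamiltonian.

A \emph{word} is a sequence $\sigma=(\sigma_1,\dots,\sigma_m)$ of steps with $m$ even. Let $\PP_m$ be the space of closed polygons $q=(q_k)_{k\in\Z/m}$ in $\R^{2n}$ modulo translations. Its dimension is $2n(m-1)$. Define
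$$F_\sigma(q)=-\frac12\sum_k\omega(q_k,q_{k+1})-\sum_kf_k(a_k),\qquad a_k=\frac{(-1)^k}{2}(q_{k+1}-q_k).$$
Put $w_k=(-1)^{k+1}q_k$ and $e_k=w_{k+1}-w_k-J\nabla f_k(a_k)$. Then $a_k=\frac12(w_k+w_{k+1})$ and
$$\nabla_{q_k}F_\sigma=\frac{(-1)^k}{2}J(e_k+e_{k-1}).$$
Translating $q$ by $b$ adds $2(-1)^kb$ to $e_k$. Hence a critical point has a unique representative with all $e_k=0$, that is, with $w_{k+1}=\sigma_k(w_k)$. Critical points of $F_\sigma$ thus correspond to fixed points of $\sigma_m\circ\dots\circ\sigma_1$, and $F_\sigma$ is smooth near the nonzero ones. The word is \emph{regular} if there are no nonzero ones. Set
$$N(\sigma)=\{F_\sigma\leq0\},\qquad V_e(\sigma)=H^{\rm BM}_{e+nm}(N(\sigma)).$$

Let $\sigma,\sigma',\rho$ be words, with $\sigma'$ possibly empty. Take a polygon for $\sigma\sigma'$ and insert a polygon for $\rho$, based at its first vertex, at the vertex separating $\sigma$ from $\sigma'$. This is a linear embedding under which the functions $F$ add. It gives a proper map
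\begin{equation}\label{eq_insert}
N(\sigma\sigma')\times N(\rho)\to N(\sigma\rho\sigma').
\end{equation}
For empty $\sigma'$ we call it \emph{concatenation}. Concatenation is associative and induces a product $V(\sigma)\otimes V(\rho)\to V(\sigma\rho)$ of degree zero.

\begin{lem}\label{lem_inv}
{\rm(a)} Along a smooth path of regular words the cones $N(\sigma)$ form a trivial bundle. The resulting identifications of the spaces $V(\sigma)$ commute with inclusions and with \eqref{eq_insert}, as long as all words involved stay regular.

{\rm(b)} For $\rho=(\id,\id)$ we have $N(\rho)=\PP_2\simeq\R^{2n}$, and \eqref{eq_insert} induces an isomorphism $V(\sigma\sigma')\to V(\sigma\rho\sigma')$.
\end{lem}

\begin{proof}
(a) By homogeneity, a word is regular exactly when $0$ is a regular value of $F_\sigma$ on the unit sphere, so the links are isotopic. The inclusion of each fiber into the total space is therefore an isomorphism in $H^{\rm BM}_*$, and the maps in question extend to the total spaces.

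(b) By cyclic symmetry we may assume $\sigma'$ empty. The vertex $q_{m+2}$ enters $F_{\sigma\rho}$ only through the term $-\frac12\omega(q_{m+1}-q_1,q_{m+2})$. Where $q_{m+1}\neq q_1$, the map forgetting $q_{m+2}$ has closed half-spaces as fibers in $N(\sigma\rho)$. This open subset therefore has zero compactly supported cohomology. Its complement is $N(\sigma)\times\PP_2$.
\end{proof}

\subsection{The homology of a Reeb flow}

Let $Y=\{G=1\}$ be star-shaped, with $G$ positive and $2$-homogeneous. The Hamiltonian flow of $G$ extends the Reeb flow and is also denoted by $\varphi_t$. Let $A$ be the least period of a closed orbit. A time $t\in\R$ is \emph{regular} if $\varphi_t$ has no nonzero fixed point.

A \emph{word for $t$} is a word $(\varphi_{t_1},\dots,\varphi_{t_m})$ with $\sum t_k=t$. Those of a given length form a convex set. By Lemma \ref{lem_inv}, their homology $V(t)$ is well defined up to isomorphism for regular $t$. For regular $t<t'$, words with $t_k\leq t_k'$ give an inclusion of cones and a \emph{continuation map} $V(t)\to V(t')$. By the same lemma, the ranks of continuation maps and of products do not depend on the words used.

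\begin{definition}
A sequence $(t_1,\dots,t_k)$ of regular times with regular sum is essential if the product $V(t_1)\otimes\dots\otimes V(t_k)\to V(t_1+\dots+t_k)$ is nonzero.
\end{definition}

A sequence stays essential under deformations which keep its entries and their sum regular. By associativity, a block of consecutive entries of an essential sequence is essential whenever its sum is regular.

\begin{lem}\label{lem_basic}
{\rm(a)} For $0<t<A$, the space $V(t)$ is $\F_p$ in degree $0$.

{\rm(b)} For regular $t>0$, the Euler characteristic of $V(t)$ is $1$. If $pt$ is regular, then $\dim V(t)\leq\dim V(pt)$.

{\rm(c)} If $Y\subset Z_R$ and $C>2\pi R^2$, then $V(t)\to V(t')$ vanishes for all regular $t,t'$ with $t'-t\geq C$.
\end{lem}

\begin{proof}
(a) For small $t>0$ we have $N(\varphi_{t/2},\varphi_{t/2})=\PP_2$.

(b) For a prime $\ell$, the group $\Z/\ell$ acts on $N(\sigma^\ell)$ by shifting vertices, with fixed set $N(\sigma)$. The inequality is the Smith inequality for $\ell=p$. Moreover $\chi(V(t))\equiv\chi(V(t/\ell))$ mod $\ell$, see \cite[Ch.~III]{Br} for both facts. The right side equals $1$ for all large $\ell$.

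(c) For small $\kappa>0$ we have $G\geq G_0:=(x_n^2+y_n^2)/(2R^2)+\kappa|w|^2$. Let $\rho$ and $\rho_0$ be words of length $m$ with equal steps for the time $t'-t$, for $G$ and $G_0$ respectively. Choose $\kappa$ so that $\rho_0$ is regular. The quadratic form associated with $G_0$ has index $nm$ at small positive times, decreases strictly with time, and degenerates before time $2\pi R^2$. So $F_{\rho_0}$ has index greater than $nm$, and $V_0(\rho_0)=0$. The concatenation $\PP_2^{m/2}\to N(\rho_0)\subset N(\rho)$ is therefore zero in homology. If $\sigma$ is a word for $t$, it follows that
$$N(\sigma)\times\PP_2^{m/2}\to N(\sigma,\id,\dots,\id)\subset N(\sigma\rho)$$
is zero in homology. The first arrow is an isomorphism by Lemma \ref{lem_inv}(b).
\end{proof}

\begin{lem}\label{lem_dual}
Let $[t,t+\delta]$ consist of regular times, with $0<\delta<A$. Then $V_{-2n-e}(-t-\delta)$ is dual to $V_e(t)$. If $V(t)\neq0$, then $(t,-t-\delta)$ is essential.
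\end{lem}

\begin{proof}
Let $\sigma,\sigma',\bar\sigma$ be words of length $m$ with equal steps for $t$, $t+\delta$ and $-t-\delta$. The reversal $(\iota q)_k=q_{2-k}$ satisfies $F_{\bar\sigma}\circ\iota=-F_{\sigma'}$. Define the linear map $\pi:\PP_{2m}\to\PP_m$ by $\pi(q)_k=q_k-q_{2-k}$ for $1\leq k\leq m$. Its kernel consists of the polygons which retrace their first half. These have zero area, so on the kernel
$$F_{\sigma\bar\sigma}=\sum_{k\leq m}\big(f'_k(a_k)-f_k(a_k)\big),$$
which is positive away from $0$. Hence $\pi$ is proper on $N(\sigma\bar\sigma)$.

Concatenation followed by $\pi$ is the map $(q,q')\mapsto q-\iota q'$. The induced pairing, with values in $H_*^{\rm BM}(\PP_m)=\F_p$, is up to sign the linking pairing of the links of $\{F_\sigma\leq0\}$ and $\{F_{\sigma'}\geq0\}$. Since $[t,t+\delta]$ is regular, the second link is a deformation retract of the complement of the first. The pairing is perfect by Alexander duality, and it factors through the product. The degrees follow from $\dim\PP_m=2nm-2n$.
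\end{proof}

When $V(t)$ is one-dimensional we denote its degree by $D(t)$. We write $t^{[k]}$ for $k$ consecutive entries equal to $t$.

\begin{lem}\label{lem_smith}
Assume that the entries and the sums of the sequences below are regular times at which $V$ is one-dimensional.

{\rm(a)} If $D(pt)=pD(t)$, then $(t^{[p]})$ is essential.

{\rm(b)} If $(pt,u^{[p]})$ is essential, then $(t,u)$ is essential. The converse holds if $D(pt+pu)=D(pt)+pD(u)$.
\end{lem}

\begin{proof}
Let $g:X\to X'$ be a proper equivariant map between closed cones with linear $\Z/p$-actions, and suppose that $H_c^*(X)$ and $H_c^*(X')$ are one-dimensional. Their equivariant compactly supported cohomologies are free of rank one over $H^*(B\Z/p)$, and $g$ acts as multiplication by a class $e$. The degree of $e$ is the difference of the two degrees. By the localization theorem \cite[Ch.~VII]{Br}, the fixed sets have one-dimensional cohomology, and $g$ is nonzero on it exactly when $e$ becomes a unit after inverting the generator of $H^2(B\Z/p)$. On the other hand, $g$ is nonzero on $H_c^*$ exactly when $e$ is a nonzero scalar. So if $g$ is nonzero in homology, then so is its restriction to the fixed sets. The converse holds when the two degrees agree.

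Let $\sigma$ and $\rho$ be long words for $t$ and $u$. For (a), apply this to the concatenation $N(\sigma)^p\to N(\sigma^p)$, which is the identity of $N(\sigma)$ on fixed sets. For (b), apply it to the map
$$N(\sigma^p)\times N(\rho)^p\to N\big((\sigma\rho)^p\big)$$
that inserts one polygon after each copy of $\sigma$. It is equivariant, and on fixed sets it is the concatenation $N(\sigma)\times N(\rho)\to N(\sigma\rho)$. Now forget the action, deform $\sigma^p$ through words for $pt$ until all the time lies in its first block, and delete the identity steps. By Lemma \ref{lem_inv}, the displayed map has the rank of the product $V(pt)\otimes V(u)^{\otimes p}\to V(pt+pu)$.
\end{proof}

\subsection{Local homology}

Let $c>0$ be an isolated period, carried by finitely many closed orbits. Let $F_t$ be the function of the word for $t$ with $m$ equal steps. Since $\partial_tF_t<0$ on the unit sphere of $\PP_m$, the equation $F_{\tau(q)}(q)=0$ defines a $C^1$ function $\tau$ near $\{F_c=0\}$ in the sphere. Its sublevel sets are the links of the cones $\{F_t\leq0\}$. Each closed orbit $\gamma$ of period $c$ gives an isolated critical circle $\Gamma$ of $\tau$. Put
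$$L_e(\gamma)=H_{e+nm-1}\big(\{\tau<c\}\cup\Gamma,\{\tau<c\}\big).$$
Morse theory gives an exact sequence
\begin{equation}\label{eq_exact}
\cdots\to V_e(c-0)\to V_e(c+0)\to\bigoplus_\gamma L_e(\gamma)\to V_{e-1}(c-0)\to\cdots.
\end{equation}

We use the standard properties of critical groups \cite{Ch,GM}. They show that $L(\gamma)$ is independent of $m$. Indeed, redistributing the time among the steps deforms $\tau$ and keeps $\Gamma$ uniformly isolated. When two identity steps are appended, a $t$-dependent change of the variable $q_{m+2}$ turns the new function into $F_t$ plus a fixed nondegenerate quadratic form of index $2n$.

Set $\ind(\gamma)=\mu_-(\gamma)-n-1$.

\begin{lem}\label{lem_local}
{\rm(a)} If $L_e(\gamma)\neq0$, then $\Delta(\gamma)-2n+1\leq\ind(\gamma)+1\leq e\leq\Delta(\gamma)$.

{\rm(b)} If $L_{\ind(\gamma)+1}(\gamma)\neq0$, then $L(\gamma)$ is two-dimensional, with degrees $\ind(\gamma)+1$ and $\ind(\gamma)+2$.

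{\rm(c)} Suppose that $k$ is odd, $\nu(\gamma^k)=\nu(\gamma)$, and $L(\gamma^k)$ is defined. Then $L(\gamma^k)$ is $L(\gamma)$ with degrees raised by $\ind(\gamma^k)-\ind(\gamma)$.
\end{lem}

\begin{proof}
The linearized flow $\Psi$ of $G$ along $\gamma$ is the sum of the transverse one and the identity of a plane. So $\mu_-(\Psi)=\mu_-(\gamma)-1$ and $\nu(\Psi)=\nu(\gamma)+2$. The Morse index of a generating function is the Conley--Zehnder index plus a constant depending only on the number of variables \cite{Vi,Th}. For a small positive rotation these indices are $nm$ and $n$. Hence the Hessian of $F_c$ along $\Gamma$ has index $nm+\ind(\gamma)$. The radial direction lies in its kernel, so $\tau$ has the same index and has nullity $\nu(\gamma)+1$.

By the splitting lemma along $\Gamma$, the group $L_e(\gamma)$ is the critical group of degree $e-\ind(\gamma)-1$ of the restriction of $\tau$ to a submanifold of dimension $\nu(\gamma)+1$ containing $\Gamma$. The coefficients are twisted by the orientations of the negative bundle. With (I1), this gives (a). If the critical group of degree zero is nonzero, then $\Gamma$ is a local minimum on this submanifold and the coefficients are untwisted. The critical groups are then those of a circle, which gives (b).

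For (c), use lengths $m$ and $km$. The function $\tau$ for $\gamma^k$ is $\Z/k$-invariant, and on the fixed set it is $k$ times the function for $\gamma$. Since the nullities agree, its Hessian is nondegenerate in the directions normal to the fixed set. The negative part of this normal bundle carries a fiberwise $\Z/k$-action without nonzero fixed vectors. As $k$ is odd, it has a complex structure and is orientable. The splitting lemma and the Thom isomorphism give (c).
\end{proof}

\section{The homology at return times}\label{sec_return}

Fix the data $T_i,\Phi_i,R$ of Theorem \ref{theo_rec}, and let $Y$ satisfy its hypotheses for some $s\geq\max T_i$. Then $A=\min T_i$, and the non-regular times in $[-s,s]$ are the points of $\Sigma=\bigcup T_i\Z$. All iterates of the $\gamma_i$ have $\ind\geq0$, and $\Delta_i:=\Delta(\Phi_i)\geq2$ by (I1).

Fix $C>\max\{A,2\pi R^2\}$ and an integer $j_0\geq4C/A$. Let $\Theta_i$ consist of $\Delta_i/2$ and of the numbers $\theta\in[0,1)$ for which $e^{2\pi\sqrt{-1}\theta}$ is an eigenvalue of $\Phi_i$. Let $M$ be $2\cdot j_0!$ times a common denominator of the rational elements of $\bigcup\Theta_i$.

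\begin{definition}
A number $T>0$ is an $\eta$-return time if there are positive multiples $m_i$ of $M$ such that $|T-m_iT_i|<\eta$ and ${\rm dist}(m_i\theta,\Z)<\eta$ for all $i$ and all $\theta\in\Theta_i$. We let $d_i$ be the even integer nearest to $m_i\Delta_i$.
\end{definition}

Consider the homomorphism from $\R$ to a torus given by
\begin{equation}\label{eq_h}
h(t)=\Big(\frac{t}{MT_i},\ \frac{t\theta}{T_i}\Big)_{1\leq i\leq r,\ \theta\in\Theta_i}\mod1.
\end{equation}
Every large $T$ with $h(T)$ close enough to $0$ is an $\eta$-return time. In particular the $\eta$-return times have bounded gaps.

\begin{lem}\label{lem_rec}
There are $\eta_0\in(0,A/4)$ and $T_0>3C$, depending only on the data, such that the following holds for each $\eta_0$-return time $T\geq T_0$ and for the orbits below that have period less than $s$.

{\rm(a)} For $1\leq j\leq j_0$,
$$\ind(\gamma_i^{m_i+j})=d_i+\ind(\gamma_i^j),\qquad\ind(\gamma_i^{m_i-j})\leq d_i-2n-2-\ind(\gamma_i^j).$$
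Moreover $L(\gamma_i^{m_i\pm j})$ is $L(\gamma_i^j)$ shifted by the difference of the indices.

{\rm(b)} Let $L_e(\gamma_i^{m_i+j})\neq0$. If $j\leq0$ then $e\leq d_i$, and if $j\geq0$ then $e\geq d_i-2n+1$.

{\rm(c)} If $L_e(\gamma_i^{m_i+j})\neq0$ and $L_{e+1}(\gamma_k^{m_k+j'})\neq0$ with $|j|,|j'|\leq j_0$, then $d_i=d_k$.
\end{lem}

\begin{proof}
(a) Let $((x))$ be the odd $1$-periodic function equal to $x-\frac12$ on $(0,1)$. By (I3),
$$\mu_-(\Phi_i^k)=k\Delta_i+\sum_\theta c_\theta((k\theta))-b(k),\qquad b(k)=\sum_{k\theta\in\Z}b_\theta.$$
The sums run over the eigenvalue angles in $\Theta_i$, and $c_\theta$ is the jump of $B$ at $\theta$. The number $b_\theta$ is the mean of the one-sided limits of $B$ at $\theta$ minus its value there, so $b_\theta\geq0$. For small $\eta_0$ we have $(((m_i\pm j)\theta))=\pm((j\theta))+O(\eta_0)$, and $b(m_i\pm j)=b(j)$. Since the indices are integers,
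$$\mu_-(\Phi_i^{m_i+j})=d_i+\mu_-(\Phi_i^j),\qquad\mu_-(\Phi_i^{m_i-j})=d_i-\mu_-(\Phi_i^j)-2b(j).$$
The numbers $m_i\pm j$ are odd multiples of $j$. An eigenvalue of $\Phi_i$ is an $(m_i\pm j)$-th root of unity exactly when it is a $j$-th root of unity. So Lemma \ref{lem_local}(c) applies.

(b) This follows from Lemma \ref{lem_local}(a) and $|m_i\Delta_i-d_i|<1$.

(c) By Lemma \ref{lem_local}(a), $|d_i-d_k|$ is bounded in terms of the data. Also $d_i=T\Delta_i/T_i+O(\eta_0)$. For large $T_0$ this forces $\Delta_i/T_i=\Delta_k/T_k$, and then $d_i=d_k$.
\end{proof}

We decrease $\eta_0$ so that distinct points of $\Sigma\cap[0,4C]$ are more than $2\eta_0$ apart. If $T$ is an $\eta$-return time with $\eta\leq\eta_0$, then $\Sigma$ does not meet $[T-A/2,T-\eta]\cup[T+\eta,T+A/2]$. If $T+3C<s$, the closed orbits with period in $[T-3C,T+3C]$ have the form $\gamma_i^{m_i+j}$ with $|j|\leq j_0$.

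The next statement is the version of \cite[Theorem C]{CGG} that we need, and we follow their proof.

\begin{prop}\label{prop_one}
Given $\Lambda>0$, if $s$ is large enough in terms of $\Lambda$, $p$ and the data, then $V(t)$ is one-dimensional and $D(t)$ is even for all regular $t\in(0,\Lambda]$.
\end{prop}

\begin{proof}
Let $T\geq T_0$ be an $\eta_0$-return time with $T+3C<s$, and suppose $V_e(T+A/2)\neq0$. By Lemma \ref{lem_basic}(c), the continuation maps into and out of this space vanish over time intervals of length at least $C$. By \eqref{eq_exact}, there are orbits with $L_e(\gamma_i^{m_i+j})\neq0$ and $L_{e+1}(\gamma_k^{m_k+j'})\neq0$, where $-j_0\leq j\leq0<j'\leq j_0$. Lemmas \ref{lem_rec} and \ref{lem_local}(a) give
$$d_k\leq\ind(\gamma_k^{m_k+j'})\leq e\leq d_i=d_k.$$
So $V(T+A/2)$ lies in even degrees. Its Euler characteristic is $1$, hence it is one-dimensional.

The set $(0,\Lambda+1)\setminus\Sigma$ has finitely many components $I$. Since return times have bounded gaps, there is $k$ such that each $p^kI$ contains a time $T+A/2$ of this kind. Take $s>p^k(\Lambda+1)+3C$. Lemma \ref{lem_basic}(b) gives $\dim V\leq1$ on each $I$, and the Euler characteristic gives the rest.
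\end{proof}

\begin{prop}\label{prop_deg}
Let $\Lambda>T_0$ and let $s$ be as in Proposition \ref{prop_one}. The orbits can be numbered so that, for every $\eta\leq\eta_0$ and every $\eta$-return time $T\in[T_0,\Lambda-3C]$,
$$D(T+\theta)=d_1\quad\mbox{and}\quad D(T-\theta)=d_1-2n\qquad\mbox{for }\eta\leq\theta\leq A/2.$$
\end{prop}

\begin{proof}
Call an orbit \emph{visible} if its local homology is nonzero. Let $c<\Lambda$ be a period. If no orbit of period $c$ is visible, then $V(c-0)\to V(c+0)$ is an isomorphism. Otherwise, by \eqref{eq_exact}, the sum of the local homologies is two-dimensional, with one generator in the odd degree $D(c-0)+1$ and one in the even degree $D(c+0)$.

By Lemma \ref{lem_basic}, there is a least period $c_1\leq C$ of a visible orbit, and $D(c_1-0)=0$. So some orbit $\gamma$ of period $c_1$ has $L_1(\gamma)\neq0$. Since $\ind(\gamma)\geq0$, Lemma \ref{lem_local} shows that $\ind(\gamma)=0$ and that $L(\gamma)$ is two-dimensional with degrees $1$ and $2$. Hence $\gamma$ is the only visible orbit of period at most $c_1$. Number the orbits so that $\gamma=\gamma_1^{j_1}$.

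By Lemma \ref{lem_rec}(a), the orbits $\gamma_\pm=\gamma_1^{m_1\pm j_1}$ are visible, in degrees $\ind(\gamma_\pm)+1$ and $\ind(\gamma_\pm)+2$. Denote their periods by $c_\pm$. An orbit with period in $(c_-,T-\eta]$ or $[T+\eta,c_+)$ has the form $\gamma_i^{m_i\pm j}$ with $j\geq1$, $jT_i<c_1+2\eta$ and $\gamma_i^j\neq\gamma$. Then $jT_i\leq c_1$ by the choice of $\eta_0$. So $\gamma_i^j$ is invisible, and hence so is $\gamma_i^{m_i\pm j}$.

Since $\ind(\gamma_+)=d_1$ is even, we obtain $D(T+\theta)=D(c_+-0)=d_1$. Likewise
$$e:=D(T-\theta)=D(c_-+0)\leq\ind(\gamma_-)+2\leq d_1-2n,$$
and $L_e(\gamma_-)\neq0$. By Lemma \ref{lem_basic}(c) and \eqref{eq_exact}, we have $L_{e+1}(\gamma_k^{m_k+j})\neq0$ for some $k$ and some $0\leq j\leq j_0$. Lemma \ref{lem_rec}(b),(c) gives $e\geq d_k-2n=d_1-2n$.
\end{proof}

\section{Recurrence of boxes}\label{sec_rec}

The following lemma holds for every star-shaped hypersurface.

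\begin{lem}\label{lem_box}
For each $a>0$ there is $\epsilon_0(a)>0$ with the following property. Let $0<\epsilon<\min\{\epsilon_0(a),A/2\}$ and suppose that $(t,2\epsilon-t)$ is essential. Then $\varphi_t(U)\cap U\neq\emptyset$ for every $a$-box $U$.
\end{lem}

\begin{proof}
Fix a radial function $\beta\geq0$ supported in the interior of the ball of radius $a$, such that $2$ is a regular value and $\{\beta\geq2\}$ is a concentric ball. Transplant $\beta$ to $U$ and extend it to a $2$-homogeneous function on $\R^{2n}$, equal to zero outside the cone over $U$. Let $b_\theta$ be the Hamiltonian flow of $-\beta$.

Over the support of $\beta$ we have $\varphi_{2\theta}\circ b_\theta=\id+\theta X_{2G-\beta}+O(\theta^2)$ in the coordinates of the symplectization of the ball, and this expression depends only on $a$. The field $X_{2G-\beta}$ has no zeros there, since $2$ is a regular value. Elsewhere $b_\theta=\id$. Hence, for a suitable $\epsilon_0(a)$, the map $\varphi_{2\theta}\circ b_\theta$ has no nonzero fixed point for $0<\theta\leq\epsilon$.

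Let $\rho_\theta=(b_{\theta/m},\dots,b_{\theta/m})$ with $m$ large, and let $\sigma,\sigma'$ be words for $t$ and $2\epsilon-t$. We claim that
\begin{equation}\label{eq_zero}
V(\rho_\epsilon\sigma\sigma')=0.
\end{equation}
Deform $\sigma\sigma'$ to the word for $2\epsilon$ with equal steps, and then decrease $\epsilon$ to a very small $\theta>0$. Next move all of $b_\theta$ into the first step and all of $\varphi_{2\theta}$ into the second. The word stays regular throughout, so by Lemma \ref{lem_inv} its homology is $V(b_\theta,\varphi_{2\theta})$. The cone of this two-step word is $\{f_1+f_2\geq0\}\subset\R^{2n}$, and $(f_1+f_2)/\theta\to2G-\beta$ in $C^1$ on the unit sphere as $\theta\to0$. The link is thus a sphere with an open ball removed. It is acyclic, which proves \eqref{eq_zero}.

Suppose that $\varphi_t(U)\cap U=\emptyset$. Since $b_\theta$ is supported in the cone over $U$ and $t$ is regular, $\varphi_t\circ b_\theta$ has no nonzero fixed point for any $\theta$. So the inclusion $N(\rho_\epsilon\sigma)\subset N(\rho_0\sigma)$ is an isomorphism in homology. The product $V(\rho_0\sigma)\otimes V(\sigma')\to V(\rho_0\sigma\sigma')$ then factors through $V(\rho_\epsilon\sigma\sigma')=0$, contrary to the hypothesis.
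\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_rec}]
We first choose the constants, in terms of the data only. Let $\mathbb T$ be the closure of $h(\R)$, see \eqref{eq_h}. It is a torus. Each map $t\mapsto t/T_i$ mod $1$ extends to a nontrivial character of $\mathbb T$, whose kernel is nowhere dense. The points of order $p$ become dense in $\mathbb T$ as $p\to\infty$. So there are an odd prime $p$ and a point $\zeta\in\mathbb T$ with $p\zeta=0$ lying in none of these kernels. There is $\kappa>0$ such that ${\rm dist}(t,\Sigma)>\kappa$ whenever $h(t)$ is close enough to $\zeta$.

Fix $0<\epsilon<\min\{\kappa/4,A/(2p^2),\epsilon_0(a)\}$ and let $\eta=\min\{\epsilon,\eta_0\}$. Choose $u\geq\max\{T_0,t_0\}$ with $h(u)$ so close to $\zeta$ that $T=pu$ is an $(\eta/p^2)$-return time and
\begin{equation}\label{eq_far}
{\rm dist}(u,\Sigma)>\kappa,\qquad{\rm dist}(u+T,\Sigma)>\kappa.
\end{equation}
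Let $s$ be given by Proposition \ref{prop_one} for $\Lambda=p^2T+3C$. We show that the theorem holds with $t=T+\epsilon$.

Let $Y$ be as in the statement. For $1\leq k\leq p^2$, the time $kT$ is an $\eta$-return time, with integers $km_i$ and $kd_i$. Write $d=d_1$. Proposition \ref{prop_deg} and Lemma \ref{lem_dual} give
\begin{equation}\label{eq_D}
D(kT+\theta)=kd,\qquad D(kT-\theta)=kd-2n,\qquad D(-kT+\theta)=-kd
\end{equation}
for $\epsilon\leq\theta\leq p^2\epsilon$. All spaces $V$ below are one-dimensional. So if an entry of an essential sequence is replaced by an essential sequence with that sum, the result is essential. Put
$$t_+=T+\epsilon,\qquad t_-=-T+\epsilon,\qquad t_*=T-(2p+2)\epsilon.$$

\emph{Step 1.} By \eqref{eq_D} and Lemma \ref{lem_smith}(a), the sequences $(t_\pm^{[p]})$ and $((pt_\pm)^{[p]})$ are essential. Hence $(t_\pm^{[p^2]})$ is essential, and so is its block $(t_\pm^{[p+1]})$.

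\emph{Step 2.} Since $(t_+,t_+^{[p]})$ is essential, Lemma \ref{lem_smith}(b) shows that $(t_+/p,t_+)$ is essential. Now move the first entry from $t_+/p$ to $t_*/p$. It stays within $3\epsilon$ of $u$, and the sum stays within $4\epsilon$ of $u+T$. By \eqref{eq_far} both remain regular, although there are periods between $t_*$ and $t_+$. So $(t_*/p,t_+)$ is essential. By \eqref{eq_D},
$$D(t_*+pt_+)=D\big((p+1)T-(p+2)\epsilon\big)=(p+1)d-2n=D(t_*)+pD(t_+).$$
The converse in Lemma \ref{lem_smith}(b) shows that $(t_*,t_+^{[p]})$ is essential.

\emph{Step 3.} We have $(p+1)t_-=-(t_*+pt_+)-\epsilon$. By Lemma \ref{lem_dual}, the pair $(t_*+pt_+,(p+1)t_-)$ is essential. With Steps 1 and 2, it follows that
$$\big(t_*,\ t_+^{[p]},\ t_-^{[p+1]}\big)$$
is essential. This sequence contains the block $(t_+,t_-)$, whose sum $2\epsilon$ is regular. So $(t_+,2\epsilon-t_+)$ is essential, and Lemma \ref{lem_box} finishes the proof.
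\end{proof}

\section{Closing the necks}\label{sec_neck}

Let $H$ and $S_0$ be as in Theorem \ref{maintheo}, and fix a point $c$ in the interior of the convex body bounded by $S_0$. The condition on the Hessian implies that $\nabla H$ points outward. So $dH_w(w-c)>0$ at the regular points of $S_0$. In this section $\kappa$ and $C$ denote small and large positive constants, independent of $E$ and of the parameter $\eta$ introduced below.

\subsection{Coordinates}

\begin{lem}\label{lem_coord}
There is a compactly supported symplectomorphism $\psi$ of $\R^{2n}$, fixing each $P_j$, such that $K=H\circ\psi$ and $S_0'=\psi^{-1}(S_0)$ satisfy the following.

{\rm(a)} $dK_w(w-c)>0$ at the regular points of $S_0'$.

{\rm(b)} There are affine symplectic coordinates $(x,y,z)$ centered at $P_j$ in which $c=(c_0,0,0)$ with $c_0>0$, and $K$ has quadratic part \eqref{eq_Q}. Near $P_j$ we have $S_0'=\{K=0,\,x\geq0\}$, and $\partial_xK=\partial_yK=0$ on $\{x=y=0\}$.
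\end{lem}

\begin{proof}
We work near one saddle-center, in the coordinates \eqref{eq_Q}. By convexity, $S_0$ contains exactly one of the two local sheets of $H^{-1}(0)$, say the one with $x\geq0$. The body lies in its tangent cone, so $c$ belongs to the convex cone $\mathcal C=\{Q<0,\,x>0\}$. Choose a path $A_\theta$, $0\leq\theta\leq1$, of linear symplectic maps with $A_0=I$, $A_\theta c\in\mathcal C$ and $A_1c=(c_0,0,0)$. Since $Q$ has Lorentzian signature,
\begin{equation}\label{eq_cone}
-dQ_w(A_\theta c)\geq\kappa|w|
\end{equation}
for all $\theta$ and all $w\in S_0$ near $0$.

A center manifold is tangent to $\{x=y=0\}$, so it is symplectic near $0$. By Darboux's theorem it is the image of $\{x=y=0\}$ under a symplectic germ $\phi$ with $d\phi(0)=I$. Write $\phi\circ A_1$ as the composition of the linear maps $A_{\theta_{k-1}}^{-1}A_{\theta_k}$, for a fine partition of $[0,1]$, and the germ $A_1^{-1}\phi A_1$. Each factor is $C^1$-close to the identity near $0$. Cutting off its generating function extends it to a symplectomorphism $C^1$-close to the identity with arbitrarily small support. Choose each support inside the region where the preceding factors are linear, and let $\psi$ be the composition.

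Then $\psi=\phi\circ A_1$ near $0$, its support is as small as we wish, and at every point $d\psi$ is as close as we wish to some $A_\theta$. On the support,
$$dK_w(w-c)=-dQ_{\psi(w)}(A_\theta c)+o(1)|\psi(w)|,$$
so (a) follows from \eqref{eq_cone}. Part (b) holds in the coordinates $A_1w$, because $X_K$ is tangent to $\{x=y=0\}$.
\end{proof}

Near $P_j$ write $v=(y,z)$. The set $\{\partial_xK=0\}$ is a graph $x=g(v)$, with $dg(0)=0$ and $g(0,z)=0$. Put $u=x-g(v)$ and write $K=k(u,v)$. The function $k$ again has quadratic part \eqref{eq_Q}. The flow of any Hamiltonian $\tilde k(u,v)$ satisfies
\begin{equation}\label{eq_motion}
\dot y=-\partial_u\tilde k,\qquad\dot u=\partial_y\tilde k-\langle\nabla_zg,J\nabla_z\tilde k\rangle.
\end{equation}

Let $\mathcal D_j=\{|u|\leq\delta,\ |v|\leq b\delta\}$, with $b$ large and then $\delta$ small. Then $k\geq\delta^2$ where $|v|=b\delta$. On $\mathcal D_j\cap\{u\geq0\}$ we have
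\begin{equation}\label{eq_est}
\begin{gathered}
\tfrac{\alpha}{2}u\leq-\partial_uk\leq2\alpha u,\qquad0\leq k(0,v)\leq C|v|^2,\\
\langle v,\nabla_vk\rangle\geq\kappa|v|^2-Cu^2|v|,\\
\big|\partial_yk-\langle\nabla_zg,J\nabla_zk\rangle-\alpha y\big|\leq\tfrac{\alpha}{2}(|y|+u).
\end{gathered}
\end{equation}
The first two lines follow from \eqref{eq_Q} and $\partial_uk(0,v)=0$. In the last line, the function on the left vanishes on $\{u=y=0\}$ and has zero differential at the origin.

The part of $S_0'$ outside the interiors of the $\mathcal D_j$ is compact and regular, and it meets the faces $\{u=\delta\}$ transversely. For small $E>0$ it continues to a connected piece $\mathcal M_E$ of $K^{-1}(E)$, on which $dK_w(w-c)\geq\kappa$. The set in Theorem \ref{maintheo} is
$$S_E=\psi\Big(\mathcal M_E\cup\bigcup_j\big(\mathcal D_j\cap\{k=E,\ u\geq0\}\big)\Big).$$
Its boundary is given by $u=0$, where the flow is transverse to it unless $y=0$.

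\subsection{Indices}

\begin{lem}\label{lem_index}
For all small $E>0$, every closed orbit $\gamma$ in $S_E\setminus\partial S_E$, simple or not, has $\mu_-(\gamma)\geq n+1$.
\end{lem}

\begin{proof}
We use the original Hamiltonian $H$. Choose $\delta_0$ so that the $\delta_0$-ball about each $P_j$ lies in $\psi(\mathcal D_j)$, and so that on this ball the Hessian of $H$ is bounded below by that of a fixed form of type \eqref{eq_Q}. The flow of such a form has mean index $t\sum\omega_j/\pi$ at time $t$. By (I2), the linearized flow along an arc of duration $t$ in one of these balls has mean index at least $\kappa t$.

Let $\delta_1<\delta_0$. A \emph{deep passage} of $\gamma$ is a maximal arc in a $\delta_0$-ball which meets the concentric $\delta_1$-ball. Since $\dot y>0$ for $u>0$, the orbit $\gamma$ is not contained in a $\delta_0$-ball. As $|X_H|\leq C|w-P_j|$, a deep passage lasts at least $\kappa\log(\delta_0/\delta_1)$. Fix $\delta_1$ so that each deep passage has mean index at least $2n+3c_n$.

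For small $E$, on the part of $S_E$ outside the $\delta_1$-balls, the Hessian of $H$ is uniformly positive on the tangent spaces and $dH_w(w-c)>0$. On this part $H+\frac C2(H-E)^2$ has positive-definite Hessian for large $C$. Its linearized flow along an arc differs from that of $H$ by the unipotent path $I+tC\,X_H\otimes dH$, which has mean index zero. So every arc in this part has mean index at least $-c_n$.

If $\gamma$ has $\ell\geq1$ deep passages, cut it into these and the $\ell$ complementary arcs. By (I2),
$$\Delta(\gamma)\geq\ell(2n+3c_n)-\ell c_n-2\ell c_n\geq2n,$$
and (I1) gives $\mu_-(\gamma)\geq n+1$. Suppose that $\gamma$ has no deep passage. Then near $\gamma$ the level is defined by a function which is $2$-homogeneous about $c$ and has positive-definite Hessian. Its linearized flow $\Psi$ satisfies $\mu_-(\Psi)\geq n$ by (I2), and $\mu_-(\gamma)=\mu_-(\Psi)+1$ as in Lemma \ref{lem_local}.
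\end{proof}

\subsection{The tubes}

Fix a small $E>0$. For $0<\eta\ll E$, let $\chi\geq0$ be a smooth convex function with $\chi(u)=\max\{u,0\}$ for $|u|\geq\eta$. On $\{u\leq\delta,\ |v|\leq b\delta\}$ define
$$k_\eta(u,v)=k(\chi(u),v)+\eta\,(\chi(u)-u).$$
It equals $k$ for $u\geq\eta$ and tends to $+\infty$ as $u\to-\infty$. By \eqref{eq_motion} and \eqref{eq_est}, its flow satisfies
\begin{equation}\label{eq_tube}
0<\dot y=-\partial_uk_\eta\leq2\alpha\chi+\eta(1-\chi'),\qquad|\dot u-\alpha y|\leq\tfrac\alpha2(|y|+\chi).
\end{equation}
So the \emph{tube} $\{k_\eta=E\}$ is a graph over the disk $\{v:k(\delta,v)\leq E\}$. Attaching the $l$ tubes to $\mathcal M_E$ gives a closed connected immersed hypersurface $Y_\eta$. Let $K_\eta$ denote $K$ near $\mathcal M_E$ and $k_\eta$ near the tubes.

\begin{lem}\label{lem_star}
For small $\eta$ we have $dK_\eta(w-c)\geq\kappa E$ on $Y_\eta$. Hence $Y_\eta$ is star-shaped about $c$.
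\end{lem}

\begin{proof}
We only need to consider the tubes. There, for $\delta$ small,
\begin{align*}
dK_\eta(w-c)&=\big(u+g(v)-dg_v(v)-c_0\big)\partial_uk_\eta+\langle v,\nabla_vk(\chi,v)\rangle\\
&\geq\big(\tfrac{c_0}{2}+\max\{-u,0\}\big)|\partial_uk_\eta|+\kappa|v|^2-C\chi^2|v|.
\end{align*}
For $u\geq\eta$ the first term absorbs the last, and $E\leq k(0,v)\leq C|v|^2$. For $|u|\leq\eta$ the last term is $O(\eta^2)$, and $E\leq C|v|^2+2\eta^2$. For $u\leq-\eta$ the expression is at least $\eta|u|+\kappa|v|^2$, and $E=\eta|u|+k(0,v)$. This proves the inequality. The radial projection of $Y_\eta$ to $S^{2n-1}$ is therefore a covering, and so a diffeomorphism.
\end{proof}

The Reeb vector field of $Y_\eta$, for the origin $c$, is $2X_{K_\eta}/dK_\eta(w-c)$. So Reeb time is at least $\kappa E/2$ times Hamiltonian time.

\begin{lem}\label{lem_long}
{\rm(a)} The infimum of the periods of the closed Reeb orbits of $Y_\eta$ which meet the part $\{u\leq\eta\}$ of a tube tends to infinity as $\eta\to0$.

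{\rm(b)} There are $a,t_0>0$ and an $a$-box $U$, contained in $Y_\eta$ for all small $\eta$, with the following property. For each $t\geq t_0$, the time-$t$ Reeb flow of $Y_\eta$ displaces $U$ from itself if $\eta$ is small enough.
\end{lem}

\begin{proof}
(a) Since $\dot y>0$, such an orbit is not contained in a tube. Consider a maximal arc in the tube which meets $\{u\leq\eta\}$. It begins and ends on $\{u=\delta\}$. At the minimum of $u$ we have $\dot u=0$, so \eqref{eq_tube} gives $|y|\leq\chi\leq\eta$. The Lipschitz function $\xi=|y|+\chi(u)$ satisfies $|\dot\xi|\leq C\xi+\eta$. By Gronwall's inequality, the time it needs to grow from at most $2\eta$ to $\delta$ tends to infinity as $\eta\to0$.

(b) In one tube, let $y_0>0$ satisfy $k(0,-y_0,0)=E$. Choose a box $U$ in the nonempty open subset $\{0<u<y_0/32,\ y<-y_0/2\}$ of $\{k=E\}$. For small $\eta$ it lies in $\{u>\eta\}$, where $Y_\eta$ and its contact form do not depend on $\eta$.

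Follow an orbit starting in $U$. As long as $y\leq-y_0/4$, \eqref{eq_tube} gives $\dot u\leq-\alpha y_0/16$. So the orbit reaches $\{u=\eta\}$ within Hamiltonian time $1/(2\alpha)$, and meanwhile $y$ grows by at most $y_0/32$. The corresponding Reeb time is bounded by some $t_0$ independent of $\eta$. Afterwards $\dot y\leq(2\alpha+1)\eta$. Hence $u$ keeps decreasing for a Hamiltonian time of order $1/\eta$, during which the orbit is outside $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheo}]
Let $E>0$ be small enough for the constructions above. Suppose that $S_E\setminus\partial S_E$ contains only finitely many simple periodic orbits, and let $\gamma_1,\dots,\gamma_r$ be their preimages under $\psi$. For small $\eta$, the hypersurface $Y_\eta$ agrees with $K^{-1}(E)$ near them. They are thus closed Reeb orbits of $Y_\eta$, with periods $T_i$ and transverse linearized flows $\Phi_i$ independent of $\eta$. By Lemma \ref{lem_index}, $\mu_-(\Phi_i^k)\geq n+1$ for all $k\geq1$. By Lemma \ref{lem_long}(a), given $s$, every closed orbit of period at most $s$ is an iterate of some $\gamma_i$ once $\eta$ is small.

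Move $c$ to the origin. The hypersurfaces $Y_\eta$ lie within a fixed distance of the $l$ rays through the points $P_j$. A contact isotopy of $S^{2n-1}$ moves the $l$ corresponding points into $\{x_n=y_n=0\}$. The homogeneous lift of its final map is Lipschitz and preserves $\lambda_0$. It therefore carries all the $Y_\eta$, with their contact forms, to star-shaped hypersurfaces in one cylinder $Z_R$. By Lemma \ref{lem_basic}(a),(c), each of these has a closed orbit of period at most $2\pi R^2+1$, so $r\geq1$.

Let $U$, $a$ and $t_0$ be given by Lemma \ref{lem_long}(b), and let $t$ and $s$ be given by Theorem \ref{theo_rec}. For small $\eta$ the theorem says that the time-$t$ image of $U$ meets $U$, and the lemma says that it does not. This contradiction proves the theorem.
\end{proof}

\end{document}
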